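\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\lt}{\operatorname{lt}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Liftable jets in positive characteristic]{Liftable jets and resolution of singularities in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a scheme of finite type over $\F_q[[t]]$ whose generic fibre has dimension $n$, and suppose that the characteristic exceeds $(n+1)!$. We show that Serre's Poincar\'e series of $X$ is an integral of Igusa type, without quantifiers. Its rationality therefore follows from an embedded resolution of one auxiliary hypersurface. No bound on the degrees and no tameness condition is imposed. In place of quantifier elimination, we average over lattices that are optimal for a Chow form.
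\end{abstract}
\maketitle

\section{Introduction}
Let $q$ be a power of a prime $p$, and put $O=\F_q[[t]]$ and $K=\F_q((t))$. Let $X$ be a scheme of finite type over $O$. An $m$-jet on $X$ is a point of $X(O/t^{m+1})$. It is \emph{liftable} if it is the truncation of a point of $X(O)$. When $X$ comes from a variety over $\F_q$, the liftable jets are the truncations of its $\F_q$-rational arcs.

There are two natural generating series. The Igusa series $Q(T)$ counts all jets. The Serre series is
$$P(T)=\sum_{m\ge0}a_mT^m ,$$
where $a_m$ is the number of liftable $m$-jets. Over $p$-adic fields, Igusa proved that $Q$ is rational, using resolution of singularities \cite{Ig}. Serre asked the same question for $P$ \cite{Se}, and Denef answered it by means of Macintyre's quantifier elimination \cite{De}. The motivic version of $P$ is the arithmetic Poincar\'e series of Denef and Loeser \cite{DL1}. In characteristic zero, Nicaise \cite{Ni} computed this series and its geometric analogue directly from an embedded resolution, for varieties with a resolution of a special kind. He suggested that resolution arguments should apply to any variety.

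Much less is known over $K$. The methods of characteristic zero transfer only when $p$ is large in terms of the equations of $X$. Denef and Loeser point out in \cite[\S2]{DL2} that resolution in characteristic $p$ would give the rationality of $Q$, whereas that of $P$ ``would require completely new ideas'', since no quantifier elimination is known or even conjectured. The closest results we know of concern existential \emph{sentences}. Resolution makes these decidable over $K$, by Denef and Schoutens \cite{DS}; see \cite{ADF,AF} for weaker hypotheses. To compute $P$, however, one has to measure the set of \emph{parameters} for which an existential formula holds.

In this paper we prove that resolution does suffice for $P$, provided that
$$p>(n+1)!,\qquad n=\dim X_K .$$
The degrees and coefficients of the equations are arbitrary, so wild ramification and inseparability are allowed. More exactly, we show without any resolution hypothesis that
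$$P(T)=\int_{O^M}\varphi(u)\,T^{v(u_1)}\,du ,$$
where $\varphi$ is built from absolute values of polynomials and inequalities between them. If the product of these polynomials has an embedded resolution, then $P(T)$ is rational, with a denominator of the form $\prod(1-q^aT^b)$. This is Theorem~\ref{main}.

Two restrictions remain. We do not treat $p\le (n+1)!$, and the last step, from the integral to rationality, assumes a resolution, as does Igusa's argument for $Q$. If $X$ is defined over $\F_q[t]$, embedded resolution over $\F_q$ is enough. Perry and Schreieder \cite{PS} sketch a proof of resolution when the characteristic is large compared with the dimension. This does not cover our auxiliary hypersurface, whose dimension is not bounded in terms of $n$. They also report an anonymous Lean project containing a proof in every characteristic. We have not checked the form of that result, and we keep resolution as an explicit hypothesis.

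The main idea is to enlarge the parameters by randomly chosen bases of certain optimal lattices. By concavity, the density of this random choice has a description without quantifiers. After a bounded number of choices, the solvability of our congruences has such a description too. The proof uses several older ideas. The bound $(n+1)!$ comes from Mumford's estimate for multiplicities on Chow semistable varieties \cite[\S3]{Mu}. Choosing an integral model by optimizing over lattices is in the spirit of Koll\'ar \cite{Ko}, and counting lattices by integrating over their bases is in the spirit of \cite{GSS}. The specialization argument for curves uses polynomials of minimal degree, as MacLane \cite{ML} and Kaplansky \cite{Ka} did. Our replete fields are a variant of extremal fields \cite{AKP}; Kuhlmann \cite{Ku} showed that the theory of $K$ needs some axiom of this kind.

Sections 2 and 3 fix notation and recall how a resolution computes an integral. Optimal lattices are introduced in Section 4, and Section 5 treats curves over a valued field. Section 6 contains the general theorems, which are applied to the Serre series in Section 7.

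\section{Valued fields and the Serre series}
For a valued field $H$ we write $v$ for the valuation, $\cO_H$ for its ring, $\Gamma_H$ for its group and $H^h$ for the henselization. We refer to \cite{EP} for basic valuation theory. On $K$ we put $|x|=q^{-v(x)}$, and $O$ has Haar measure $1$.

Fix a countable subfield $k_0\subset K$ that contains $\F_q(t)$ and the coefficients of the equations under study. A \emph{quantifier-free} condition is a Boolean combination of conditions $v(f)\le v(g)$, where $f,g$ are polynomials over $k_0$ and $v(0)=\infty$. An \emph{elementary function} is a finite sum
$$\sum_i c_i\,\one_{A_i}\,|f_i/g_i| ,$$
where $c_i\in\Q_{\ge0}$, the set $A_i$ is quantifier-free, and the polynomials $f_i,g_i$ over $k_0$ do not vanish on $A_i$. This class is stable under products, and under substitution of rational functions where these are defined.

A \emph{system} over $H$ is a finite set $\cS\subset H[Y_1,\dots,Y_d]$. A \emph{solution} in a valued extension $E$ is a point $y\in\cO_E^d$ such that $g(y)\in\cO_E$ for all $g\in\cS$.

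Let $X\subset\A^d_O$ be defined by polynomials $f_j$. By Greenberg's theorem \cite{Gr}, there is an integer $c\ge1$ such that, for all $m\geq 0$, each $y\in O^d$ with $f_j(y)\equiv0 \bmod t^{c(m+1)}$ for all $j$ is congruent modulo $t^{m+1}$ to a point of $X(O)$. For $x\in O^d$ and $v(\sigma)<0$, consider the system
$$\cS_{x,\sigma}=\{\sigma(Y_i-x_i)\}_i\cup\{\sigma^cf_j(Y)\}_j .$$
Let $A_X$ be the set of pairs $(x,\sigma)$ for which it has a solution in $K$.

\begin{lemma}\label{integral}
If $(x,\sigma)\in A_X$, then $\cS_{x,\sigma}$ has a solution in $X(O)$. Moreover,
$$P(T)=\frac{q^{d+1}}{q-1}\int_{O\times O^{d}}\one_{A_X}\big(x,(tu)^{-1}\big)\,|u|^{-d-1}\,T^{v(u)}\,du\,dx .$$
\end{lemma}
\begin{proof}
Let $v(\sigma)=-m-1$. By the choice of $c$, the system is solvable if and only if $x$ is congruent modulo $t^{m+1}$ to a point of $X(O)$, and that point is then a solution. Such $x$ form a set of measure $a_mq^{-d(m+1)}$. The set $v(u)=m$ has measure $(q-1)q^{-m-1}$, and the formula follows.
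\end{proof}

We will also work in nonstandard extensions of $K$. A \emph{$t$-field} is a valued field containing $\F_q(t)$, with residue field $\F_q$, in which $v(t)$ is the least positive value. This class is stable under henselization, ultrapowers, and passage to subfields containing $\F_q(t)$. We identify the convex subgroup $\Z v(t)$ with $\Z$, and call an element \emph{negligible} if its value exceeds every integer. In a $t$-field $H$ we have $\cO_H/t^m=\F_q[t]/t^m$. Hence there is a reduction homomorphism
$$\cO_H[1/t]\longrightarrow K,\qquad a\mapsto\tilde a .$$
Its source is a valuation ring, and its kernel is the maximal ideal, which consists of the negligible elements.

\section{Computing elementary integrals}\label{comp}
The material in this section is standard \cite{De,Ig}. An \emph{embedded resolution} of a nonzero polynomial $F\in K[u_1,\dots,u_M]$ is a proper birational morphism $\pi:W\to\A^M_K$ which is an isomorphism over $F\ne0$, such that $W$ is regular and $F\circ\pi=0$ is supported on a strict normal crossings divisor. Put
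$$\mathcal R=\Q\big[T,\ (1-q^aT^b)^{-1}\ :\ a\in\Z,\ b\ge1\big].$$

\begin{lemma}\label{rational}
Let $\varphi$ be an elementary function on $O^M$ whose integral over each set $v(u_1)=m$ is finite. Let $F\neq0$ be divisible by $u_1$ and by all nonzero polynomials in a description of $\varphi$. If $F$ has an embedded resolution, then $\int\varphi\,T^{v(u_1)}du\in\mathcal R$.
\end{lemma}
\begin{proof}
A regular scheme of finite type over $K$ is smooth at its rational points, and regular parameters at such a point are analytic coordinates. The compact manifold $\pi^{-1}(O^M)$ is therefore a finite disjoint union of charts $O^M$, with coordinates $w_i$, on which the values of the Jacobian and of all factors of $F$ are affine functions of
$$k=(v(w_1),\dots,v(w_M))\in\N^M$$
with integer coefficients. We discard the null set where some $w_i$ vanishes.

The integral becomes a finite combination, with positive rational coefficients, of sums $\sum_{k\in\Pi}q^{\ell(k)}T^{\ell'(k)}$. Here $\ell,\ell'$ are affine and $\Pi$ is a Presburger set. By \cite{ES}, $\Pi$ is a finite disjoint union of translates of free submonoids of $\N^M$. Each translate contributes a monomial times a product of geometric series with ratios $q^aT^b$, $b\ge0$. All terms are nonnegative and the coefficient of each $T^m$ is finite, so $b=0$ forces $a<0$.
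\end{proof}

If $F$ has coefficients in $\F_q[t]$, it is enough to resolve it as a polynomial in $M+1$ variables over $\F_q$. Indeed, $K/\F_q(t)$ is separable, so base change along $\F_q[t]\to K$ preserves regularity and normal crossings.

\section{Optimal lattices}\label{lattices}
A \emph{format} is a triple of integers $(n,r,\delta)$ with $n\ge0$ and $r,\delta\ge1$. Let $H$ be a $t$-field, let $V=H^r$ with standard basis $b_1,\dots,b_r$, and put $\Lambda_0=\cO_H^r$. A \emph{lattice} is the $\cO_H$-span of a basis of $V$. Let $R(u_0,\dots,u_n)$ be a nonzero homogeneous polynomial of degree $\delta$ on $(V^\vee)^{n+1}$.

If $e_1,\dots,e_r$ is a basis of a lattice $\Lambda$, we write $R$ in the variables $u_{ij}=u_i(e_j)$, and let $v_\Lambda(R)$ be the least value of a coefficient. In the same way, $v_\Lambda(\omega_k)$ is the least value of a coordinate of $\omega_k=b_1\wedge\dots\wedge b_k$ in the basis of $\bigwedge^kV$ induced by the $e_j$. We set
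$$\Psi(\Lambda)=v_\Lambda(R)-\kappa\,v_\Lambda(\omega_r)+\sum_{k=1}^r\epsilon_k\,v_\Lambda(\omega_k),\qquad \kappa=(n+1)!+\tfrac12 .$$
The $\epsilon_k$ are positive rational numbers with $\sum k\epsilon_k<\frac12$. They depend only on the format, and are fixed in the next lemma.

Given $s\in\cO_H\setminus\{0\}$, a lattice is \emph{admissible} if $\Lambda_0\subset\Lambda\subset s^{-1}\Lambda_0$. It is \emph{optimal} for $(R,s)$ if it maximizes $\Psi$ among the admissible lattices. We call $H$ \emph{replete} if an optimal lattice exists for every format and every $(R,s)$. This property is expressed by first-order sentences. It holds for $K$, where there are only finitely many admissible lattices.

We say that $\Lambda'$ is \emph{within $C$} of $\Lambda$ if $t^C\Lambda\subset\Lambda'\subset t^{-C}\Lambda$.

\begin{lemma}\label{local}
For each format one can choose the $\epsilon_k$ and an integer $C$ so that the following holds over $K$, for all $R$ and $s$. Any two optimal lattices are within $C$ of each other. An admissible lattice is optimal as soon as no admissible lattice within $C$ of it has a larger value of $\Psi$.
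\end{lemma}
\begin{proof}
We use the space of additive norms on $V$. For each basis $e_j$, the norms
$$\alpha\Big(\sum c_je_j\Big)=\min_j\,(v(c_j)+a_j),\qquad a\in\R^r,$$
form an apartment, in which the lattices are the integer points. Any two norms lie in a common apartment, and the space is proper for the distance $\sup|\alpha-\beta|$ \cite{GI}. In an apartment, this is the sup distance of $\R^r$.

Admissibility and $\Psi$ extend to norms in the evident way. The admissible norms form a compact set, which meets each apartment in a possibly empty box with integer vertices. On an apartment, $\alpha(R)$ and the $\alpha(\omega_k)$ are minima of affine functions of $a$. Their linear parts lie in a finite set $\Sigma$ depending only on the format. Since $\alpha(\omega_r)$ is affine, $\Psi$ is concave on each apartment. It is also Lipschitz, with a constant $B$ depending only on the format.

The coordinate hyperplanes and the hyperplanes $\sigma=\sigma'$, for $\sigma\ne\sigma'$ in $\Sigma$, cut $\R^r$ into pointed cones. Let $\mathcal W$ be the finite set of vectors of sup norm $1$ on their extremal rays. Consider the finitely many numbers
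\begin{equation}\label{slope}
\sigma_0(w)-\kappa\sum_j w_j+\sum_{k=1}^r\epsilon_k\sigma_k(w),\qquad w\in\mathcal W,\quad \sigma_0,\dots,\sigma_r\in\Sigma .
\end{equation}
Choose the $\epsilon_k$ outside finitely many hyperplanes, so that \eqref{slope} can vanish only if $\sigma_1(w)=\dots=\sigma_r(w)=0$. Let $c>0$ be a lower bound for its nonzero absolute values.

Let $\alpha^*$ maximize $\Psi$ among the admissible norms, and take any apartment through $\alpha^*$. Near $\alpha^*$, the admissible box is a union of translates of our cones, and every term of $\Psi$ is affine on each of them. If $w\in\mathcal W$ points into the box, the slope of $\Psi$ along $w$ has the form \eqref{slope} and is at most $0$.

Suppose that this slope is $0$. Then every $\alpha(\omega_k)$ is constant on a segment with direction $w$. After shrinking the segment, the minimum defining $\alpha(b_1)$ is attained throughout at one index $j_1$. Subtract multiples of $b_1$ from $b_2,\dots,b_r$ so as to clear their $j_1$-th coordinates. This does not change the $\omega_k$. Continuing in this way, we obtain vectors $b'_i$ with distinct pivots $j_i$, and a subsegment on which
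$$\alpha(\omega_k)=\alpha(b'_1)+\dots+\alpha(b'_k).$$
Indeed, the left side is at least the right side, and the triangular minor on $j_1,\dots,j_k$ gives equality. Thus $w_{j_1}+\dots+w_{j_k}=0$ for all $k$, and $w=0$, which is absurd.

So all these slopes are at most $-c$. Linearity on the cones and concavity give
$$\Psi(\alpha)\le\Psi(\alpha^*)-c\cdot\operatorname{dist}(\alpha,\alpha^*)$$
for every admissible $\alpha$. Fix an integer $C_0>B/c$, and let $\Lambda$ be an admissible lattice at distance greater than $C_0$ from $\alpha^*$. Moving a distance $C_0$ towards $\alpha^*$, in a common apartment, increases $\Psi$ by at least $cC_0$. Rounding down the coordinates loses at most $B$. This produces a better admissible lattice within $C_0$ of $\Lambda$.

Hence every admissible lattice with no such improvement is at distance at most $C_0$ from $\alpha^*$. This applies in particular to the optimal lattices. Both assertions follow, with $C=2C_0$.
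\end{proof}

\begin{lemma}\label{density}
For each format there is an elementary function $\theta(R,s,h)$ with the following property. For all $R\ne0$ over $K$ and $s\in O\setminus\{0\}$, the function $h\mapsto\theta(R,s,h)$ is a probability density on $M_r(O)$, and it is positive exactly when $h$ is invertible over $K$ and $h^{-1}\Lambda_0$ is optimal.
\end{lemma}
\begin{proof}
The lattices within $C$ of $h^{-1}\Lambda_0$ are the $h^{-1}g\Lambda_0$, where $g$ runs through a fixed finite set of representatives in $GL_r(\F_q(t))$. Admissibility of these lattices and comparisons between their values of $\Psi$ are quantifier-free conditions on $(R,s,h)$. By Lemma~\ref{local}, the set $D$ of triples for which $h^{-1}\Lambda_0$ is optimal is quantifier-free. By the same lemma, the number $\nu$ of optimal lattices, viewed as a function on $D$, takes finitely many values and has quantifier-free level sets.

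The matrices defining the same lattice as $h$ form the set $GL_r(O)h$, of measure $|\det h|^r\operatorname{vol}GL_r(O)$. We take
$$\theta=\frac{\one_D\,|\det h|^{-r}}{\nu\,\operatorname{vol}GL_r(O)}\,.\qedhere$$
\end{proof}

\section{Curves}\label{curves}
The next lemma moves a solution from the generic point of a curve to a closed point, while keeping the residue field $\F_q$ and the uniformizer $t$. The ground field may be imperfect and may have defect extensions.

\begin{lemma}\label{slice}
Let $E_1\subset E$ be $t$-fields with $\Gamma_{E_1}$ cofinal in $\Gamma_E$. Let $x\in E$ be transcendental over $E_1$, put $E_0=E_1(x)$, and suppose that $[E^h:E_0^h]$ is finite and prime to $p$. If a system over $E_1$ has a solution in $E$, then it has a solution in some $t$-field algebraic over $E_1$.
\end{lemma}
\begin{proof}
The extension $E^h/E_0^h$ has no defect, by Ostrowski's theorem, and no residue extension. Write $\Gamma_E/\Gamma_{E_0}$ as a product of cyclic groups, of orders $m_i$ prime to $p$. By Hensel's lemma, their generators are represented by elements $\alpha_i\in E^h$ with $\alpha_i^{m_i}=a_i(x)$, for nonzero polynomials $a_i$ over $E_1$. Comparing degrees, we get
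$$E^h\cong E_0^h[Z_1,Z_2,\dots]/(Z_i^{m_i}-a_i(x))_i .$$

Let $H\supset E_1$ be henselian, and let $\xi\in H$ be such that each $a_i(\xi)$ is an $m_i$-th power. If $x\mapsto\xi$ defines an embedding of valued fields $E_0\to H$, it extends to $E^h$, and the system has a solution in $H$. By the compactness theorem of logic, finitely many conditions already ensure a solution. That is, there is a finite set $S$ of nonzero polynomials over $E_1$, containing the $a_i$, such that it suffices to have:
\begin{itemize}
\item[(a)] each $a_i(\xi)$ is an $m_i$-th power in $H$;
\item[(b)] the $f(\xi)$, $f\in S$, are nonzero, and their values are ordered in the same way as those of the $f(x)$.
\end{itemize}
We will arrange this with $H$ a $t$-field algebraic over $E_1$.

Let $\Omega$ be an algebraic closure of $E^h$, let $\Omega_1$ be the algebraic closure of $E_1$ in $\Omega$, and put $\Gamma_1=\Gamma_{\Omega_1}$. For $H\subset\Omega$, write $G(H)$ for the group $H^\times$ modulo $1$-units, and $\lt(a)$ for the class of $a$. Put $G_1=G(\Omega_1)$. Both $\Omega$ and $\Omega_1$ have residue field $\overline{\F}_q$, so $G_1$ consists of all classes with value in $\Gamma_1$.

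Let $G_\Q\subset G_1$ be the divisible group of classes with rational value, and let $G_\Z=\F_q^\times t^\Z$. We call a subgroup $\cG$ \emph{good} if $\cG\cap G_\Q=G_\Z$. Since $\Q$ is convex in $\Gamma_\Omega$, a field between $E_1$ and $\Omega$ is a $t$-field exactly when its group of classes is good.

\smallskip
\emph{Claim.} There are a point $\xi\in\Omega_1$ satisfying (b), a good subgroup $\cG\subset G_1$ containing $G(E_1(\xi))$, and a homomorphism $\pi:G(E)\to\cG$, such that $\lt f(\xi)=\pi(\lt f(x))$ for all $f\in S$.
\smallskip

Grant the claim, and choose $H$ maximal among the fields between $E_1(\xi)$ and $\Omega_1$ with $G(H)\subset\cG$. It is a henselian $t$-field. Suppose that $\rho\in\cG\setminus G(H)$ satisfies $\rho^\ell=\lt(a)$, with $a\in H$ and $\ell\ne p$ prime. As $\cG$ is good, $v(\rho)\notin\Gamma_H$. Adjoining an $\ell$-th root of $a$ with class $\rho$ then gives a field whose group of classes is $\langle G(H),\rho\rangle$, contrary to maximality. So $\cG/G(H)$ has no torsion prime to $p$. Now $\lt a_i(\xi)=\pi(\lt\alpha_i)^{m_i}$, so $\pi(\lt\alpha_i)\in G(H)$, and Hensel's lemma gives (a).

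It remains to prove the claim. For $c\in\Omega_1$, consider the disc
$$B_c=\{\xi\in\Omega_1\ :\ v(x-\xi)\ge v(x-c)\}.$$
If a nonzero polynomial $f$ over $\Omega_1$ has no root in $B_c$, factoring it shows that
\begin{equation}\label{stable}
\lt f(\xi)=\lt f(x)\qquad\text{for all }\xi\in B_c .
\end{equation}

First, suppose that $v(x-c)\in\Gamma_1$ for all $c$. Then $G(E)\subset G_1$, and the values $v(x-c)$ have no maximum. Choose $c$ so that $B_c$ contains no root of a member of $S$, and choose $\xi\in B_c$ of least degree over $E_1$. Formula \eqref{stable} applies to the members of $S$, and to all nonzero polynomials over $E_1$ of degree less than that of $\xi$. The claim holds with $\cG=G(E)$ and $\pi$ the identity.

Now suppose that $v(x-c)\notin\Gamma_1$ for some $c$, and put $B=B_c$. Then $v(x-\xi)=v(x-c)$ for all $\xi\in B$. Hence a nonzero polynomial $f$ over $\Omega_1$ has a root in $B$ if and only if $v(f(x))\notin\Gamma_1$. Let $\phi$ be a monic polynomial over $E_1$, of least degree, with a root in $B$. Call a polynomial over $E_1$ \emph{small} if its degree is less than $\deg\phi$. Nonzero small polynomials satisfy \eqref{stable}. Their classes form a group $G_0$, namely $G(E_1(c'))$ for any root $c'\in B$ of $\phi$.

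The image of $\Gamma_E$ in $\Gamma_\Omega/\Gamma_1$ is infinite cyclic. So we can write
$$G(E)=G'\times\tau^\Z,\qquad G'=G(E)\cap G_1\supset G_0,\qquad \lt\phi(x)=g\tau^k,$$
with $g\in G'$ and $k>0$. Since $G_\Q/G_\Z$ is divisible, $G'$ is contained in a good subgroup $\cG$ with $\cG\cdot G_\Q=G_1$. We let $\pi$ be the identity on $G'$. We still have to choose $\pi(\tau)\in\cG$; put $\rho=g\,\pi(\tau)^k$.

Expand each $f\in S$ as $\sum f_i\phi^i$, with $f_i$ small. At $x$, the nonzero terms of one expansion have distinct values. The order relations among the values of all terms of all these expansions depend on $v(\phi(x))$ only through finitely many strict comparisons with elements of $\Gamma_1$. Using cofinality, choose $\beta\in\Gamma_1$ with $\beta>v(\phi(x))$ so that these comparisons do not change between $v(\phi(x))$ and $\beta$. The difference $\beta-v(\phi(x))$ is not rational, hence exceeds every integer. As $v(\cG)+\Q=\Gamma_1$, we can choose $\pi(\tau)$ with $v(\rho)\in\beta+\Q$. After multiplying it by a power of $t$, we have
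$$v(\phi(x))<v(\rho)<\beta .$$

Let $e$ be the order of $v(\rho)$ modulo $v(G_0)$. It is finite, since $v(G_0)\supset\Gamma_{E_1}$. As $\cG$ is good, $\rho^e=\lt h(x)$ for a small polynomial $h$. We look for a root $\xi\in B$ of $\Phi=\phi^e-h$ with $\lt\phi(\xi)=\rho$.

Take $b\in\Omega_1$ with class $\rho$. Since $v(\phi(x)-b)\notin\Gamma_1$, there is $\xi_0\in B$ with $\phi(\xi_0)=b$. Let $c'$ be a root of $\phi$ nearest to $\xi_0$; it lies in $B$. Then
$$v(\Phi(\xi_0))>v(h(x))=v(\Phi(c')).$$
So some root $\xi$ of $\Phi$ is closer to $\xi_0$ than to $c'$, that is, $v(\xi-\xi_0)>v(\xi_0-c')$. It follows that $\xi\in B$ and $\lt\phi(\xi)=\rho$.

Every element of $E_1(\xi)$ has the form $\sum_{i<e}f_i(\xi)\phi(\xi)^i$ with $f_i$ small, and the nonzero terms of such a sum have distinct values. Hence $G(E_1(\xi))\subset\langle G_0,\rho\rangle\subset\cG$. By the choice of $\beta$, the terms in the expansions of the members of $S$ are ordered at $\xi$ as they are at $x$. This gives (b) and the formula $\lt f(\xi)=\pi(\lt f(x))$.
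\end{proof}

\section{General results}
We first show that a replete field decides the solvability of systems in low dimension.

\begin{theorem}\label{descent}
Let $L\subset E$ be $t$-fields, with $L$ replete. Let $\cS$ be a system over $L$ with a solution $y$ in $E$, and let $n$ be the transcendence degree of $L(y)/L$. If $p>(n+1)!$, then $\cS$ has a solution in $L^h$.
\end{theorem}
\begin{proof}
We argue by induction on $n$, and begin with a reduction.

\begin{lemma}\label{reduce}
Without increasing $n$, we may assume that $E=L(y)$ and that:
\begin{itemize}
\item[(i)] the reduction map $\cO_L\to O$ is onto, and $\Gamma_L$ is cofinal in $\Gamma_E$;
\item[(ii)] if monomials $\eta_1,\dots,\eta_r$ in $y$ are linearly independent over $L$, there is $\gamma\in\Gamma_L$ such that $v(\sum c_j\eta_j)\le\gamma$ for all $c\in L^r$ with $\min v(c_j)=0$.
\end{itemize}
\end{lemma}
\begin{proof}[Proof of the lemma]
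Fix an ultrafilter on $\Gamma_L\times\N$ that contains all products of final segments, and denote ultrapowers by a star. For a $t$-field $H\supset L$, let $\Delta$ be the convex hull of $\Gamma_L$ in $\Gamma_{H^*}$. Let $H^\sharp$ be the residue field of $H^*$ for the coarser valuation with group $\Gamma_{H^*}/\Delta$. With the induced valuation, $H^\sharp$ is a $t$-field containing $L$, with value group $\Delta$. Its valuation ring reduces onto $O$, and it is henselian if $H$ is.

The field $L^\sharp$ is replete. To see this, lift a given pair $(R,s)$ to the replete field $L^*$. Admissible lattices over $L^*$ are given by integral matrices $h$ with $sh^{-1}$ integral. They reduce onto the admissible lattices over $L^\sharp$. For such lattices $v_\Lambda(R)$ and the $v_\Lambda(\omega_k)$ lie in $\Delta$, so this reduction preserves $\Psi$.

The image $y^\sharp$ of $y$ in $E^\sharp$ solves $\cS$, and satisfies every polynomial equation that $y$ satisfies over $L$. Conversely, a solution in $(L^\sharp)^h$ gives one in the henselian field $(L^h)^\sharp$. Any lift of it is a solution in $(L^h)^*$, so there is a solution in $L^h$. We may therefore replace $(L,E,y)$ by $(L^\sharp,E^\sharp,y^\sharp)$.

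Iterating gives triples $(L_i,E_i,y_i)$, which satisfy (i) for $i\ge1$. Let $I_i\subset L_i[Y]$ be the ideal of $y_i$. The polynomial ring over $\bigcup L_i$ is Noetherian, so $I_{i+1}=I_iL_{i+1}[Y]$ for some $i\ge1$. Suppose that (ii) fails at this stage. Choosing a counterexample for each $\gamma\in\Gamma_L$, we get a primitive vector $c$ over $L_i^*$ for which $v(\sum c_j\eta_j)$ exceeds $\Delta$. Its image is a nontrivial linear relation over $L_{i+1}$ among the same monomials in $y_{i+1}$. This contradicts the equality of ideals. So we can use $L_i\subset L_i(y_i)$.
\end{proof}

\begin{lemma}\label{projection}
Under these assumptions, there is a transcendence basis $x_1,\dots,x_n$ of $E/L$ such that $E$ is generated over $L$ by finitely many elements, each of degree at most $(n+1)!$ over $L(x_1,\dots,x_n)^h$.
\end{lemma}
\begin{proof}[Proof of the lemma]
Let $d_0$ be the degree of the Zariski closure of $y$ in $\Pro^d_L$. Choose monomials $\eta_1,\dots,\eta_r$ in $y$ that form a basis of the $L$-span of the monomials of degree at most $D$. Regard $\eta=(\eta_j)$ as an element of $V\otimes E$, where $V=L^r$. The closure $W$ of this point in $\Pro^{r-1}_L$ has dimension $n$ and degree $d_0D^n$, while $r\sim d_0D^n/n!$ as $D\to\infty$.

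Let $R(u_0,\dots,u_n)$ be the Chow form of $W$, taken with the multiplicities of $W\otimes\bar L$, so that it is defined over $L$. We use three standard properties. It is homogeneous of total degree $\delta=(n+1)d_0D^n$. It is invariant under the action of $SL_{n+1}$ on $(u_0,\dots,u_n)$. It vanishes whenever the linear forms $u_i$, over any extension field, have a common zero on $W$. Since $\delta/r\to(n+1)!$, we can fix $D\geq1$ with $\delta<\kappa r$.

Take $\gamma$ as in (ii), choose $s\in\cO_L\setminus\{0\}$ with $v(s)>\gamma$, and let $\Lambda$ be optimal for $(R,s)$. We have
$$\Psi(t\Lambda)-\Psi(\Lambda)=\kappa r-\delta-\sum k\epsilon_k>0 ,$$
so $t\Lambda$ is not admissible. This means that $\Lambda_0\not\subset t\Lambda$. Hence some linear form is integral on $\Lambda$ and primitive on $\Lambda_0$. Write $\eta=\lambda\eta'$, with $\eta'$ primitive in $\Lambda\otimes\cO_E$. Applying (ii) to this linear form gives $v(\lambda)\le\gamma$.

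By (i), there is a basis $e_1,\dots,e_r$ of $\Lambda$ in which $\eta'-e_1$ has negligible coordinates. The identity
$$se_1=(s/\lambda)\,\eta+s(e_1-\eta')$$
shows that $se_1\in t\Lambda_0$. So the lattice $\Lambda'$ with basis $t^{-1}e_1,e_2,\dots,e_r$ is admissible.

Scale $R$ so that $v_\Lambda(R)=0$, and let $\tilde R\in K[u_{ij}]$ be its reduction. Let $\mu$ be the least total degree of a monomial of $\tilde R$ in the variables $u_{01},\dots,u_{n1}$ of the first column. Monomials of $R$ of smaller degree in this column have negligible coefficients, so $v_{\Lambda'}(R)\ge\mu$. In passing from $\Lambda$ to $\Lambda'$, the value of $\omega_r$ increases by $1$, and the value of no $\omega_k$ decreases. Optimality now gives $0\ge\mu-\kappa$. Therefore
$$\mu\le(n+1)!\,.$$

We turn this bound into a projection. Let $\ell=e_1^\vee$ and $\zeta=\eta'/\ell(\eta')$, so that $\zeta$ reduces to $e_1$. For every linear form $u$, the form $u-u(\zeta)\ell$ vanishes at $\zeta$. Substituting such forms in $R$ and reducing, we see that $\tilde R$ vanishes when the first column is zero. Thus $\mu\ge1$.

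The part $\tilde R_\mu$ of degree $\mu$ in the first column is nonzero, homogeneous and $SL_{n+1}$-invariant. So it is nonzero at some matrix over $K$ whose first column is $(1,0,\dots,0)$. Lift the last $n$ rows of this matrix to linear forms $u_1,\dots,u_n$ over $\cO_L[1/t]$. The elements $x_i=u_i(\zeta)$ are negligible. Put $E_0=L(x_1,\dots,x_n)$.

For $u$ in the $\cO_L[1/t]$-span of $e_2^\vee,\dots,e_r^\vee$, consider
$$Q_u(Z)=R(u-Z\ell,\ u_1-x_1\ell,\ \dots,\ u_n-x_n\ell)\in E_0[Z].$$
The negligible element $u(\zeta)$ is a root of $Q_u$, and
$$\tilde Q_u(Z)\equiv(-Z)^\mu\,\tilde R_\mu(\tilde u+\ell,\tilde u_1,\dots,\tilde u_n)\pmod{Z^{\mu+1}} .$$
The coefficient on the right is nonzero for $\tilde u$ in a nonempty Zariski open set. For such $u$, exactly $\mu$ roots of $Q_u$ are negligible, counted with multiplicity. All conjugates of $u(\zeta)$ over $E_0^h$ have the same value, so $u(\zeta)$ has degree at most $\mu$ over $E_0^h$.

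As $K$ is infinite, these forms $u$ contain a basis of the span of $e_2^\vee,\dots,e_r^\vee$. The corresponding elements $u(\zeta)$ generate $E$ over $L$. In particular $E/E_0$ is algebraic, and the $x_i$ form a transcendence basis.
\end{proof}

We can now finish the induction. If $n=0$, Lemma~\ref{projection} says that $E\subset L^h$. If $n>0$, it shows that $E^h$ is generated over $E_0^h$ by finitely many elements of degree less than $p$. These are separable, and the Galois closure of $E^h/E_0^h$ has degree prime to $p$. Lemma~\ref{slice}, with $E_1=L(x_1,\dots,x_{n-1})$, gives a solution of $\cS$ in a $t$-field of transcendence degree $n-1$ over $L$. The induction hypothesis applies to this solution.
\end{proof}

We return to the field $K$, and allow parameters. Let $\cS\subset k_0[z_1,\dots,z_a,Y_1,\dots,Y_d]$ be finite, and let $U\subset K^a$ be quantifier-free. Denote by $A$ the set of $z\in U$ for which the system $\cS_z$ has a solution in $K$. We assume that there is a closed subscheme $X_0\subset\A^d_{k_0}$, of dimension at most $n$, which contains a solution of $\cS_z$ in $K$ for every $z\in A$. This is automatic if $d\le n$.

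\begin{theorem}\label{elim}
If $p>(n+1)!$, there are an integer $M$ and elementary functions $\varphi^+,\varphi^-$ on $K^a\times O^M$ such that, for every $z\in K^a$,
$$\one_A(z)=\int_{O^M}\varphi^+(z,h)\,dh,\qquad \one_{U\setminus A}(z)=\int_{O^M}\varphi^-(z,h)\,dh .$$
\end{theorem}
\begin{proof}
We draw up an infinite list of tasks. The $i$-th task consists of a format $(n_i,r_i,\delta_i)$, a form $R_i$ of this format with coefficients in $k_0[z,h_1,\dots,h_{i-1}]$, and two elements $s_i',s_i''$ of this ring. It introduces a new $r_i\times r_i$ matrix of variables $h_i$. Since $k_0$ is countable, we can arrange that every such datum in the variables $z,h_1,h_2,\dots$ occurs as a task.

At a given point, call the $i$-th task \emph{valid} if $R_i\ne0$, $s_i's_i''\ne0$ and $v(s_i')\ge v(s_i'')$. Where it is valid, put $\theta_i=\theta(R_i,s_i'/s_i'',h_i)$, with $\theta$ as in Lemma~\ref{density}. Elsewhere put $\theta_i=1$. Each $\theta_i$ is elementary, and is a probability density in $h_i\in M_{r_i}(O)$ for all values of the earlier variables.

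A \emph{run} is a sequence $(z,h_1,h_2,\dots)$ over $K$, with integral $h_i$, at which all $\theta_i$ are positive. Every finite sequence with this property extends to a run. A quantifier-free condition $\psi(z,h_1,\dots,h_l)$ is \emph{sound} if, over $K$, it implies that $\cS_z$ has a solution. We claim that there are finitely many sound conditions such that every run with $z\in A$ satisfies one of them.

Suppose not. Enumerate the sound conditions, and for each $j$ choose a run with $z\in A$ that satisfies none of the first $j$. These runs define a sequence $(z,h_1,h_2,\dots)$ in a nonprincipal ultrapower $K^*$, and this sequence satisfies no sound condition. Put
$$L=k_0(z,h_1,h_2,\dots)\subset K^*.$$
Scaling $R$ does not change its optimal lattices, so every pair $(R,s)$ over $L$ is represented by a valid task. For that task, $h_i^{-1}\Lambda_0$ is optimal over $K^*$ by \L o\'s's theorem. It is defined over $L$, hence is optimal over $L$. Thus $L$ is replete.

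By \L o\'s's theorem again, $\cS_z$ has a solution in $X_0(K^*)$. Its transcendence degree over $L$ is at most $n$. Theorem~\ref{descent} gives a solution in $L^h$, and therefore in every henselian valued field containing $L$. In other words, the axioms of henselian valued fields over $k_0$, together with the quantifier-free conditions satisfied by $(z,h_1,h_2,\dots)$, imply that $\cS_z$ is solvable. By compactness, one such condition suffices. It is sound, and this contradiction proves the claim.

Let $\psi$ be the disjunction of the finitely many conditions in the claim, and suppose that it involves only $z,h_1,\dots,h_l$. Put $\Theta=\theta_1\cdots\theta_l$. Wherever $z\in U$ and $\Theta>0$, the condition $\psi$ holds if and only if $z\in A$. Integrating successively over $h_l,\dots,h_1$ gives $\int\Theta\,dh=1$ for every $z$. So we can take
$$\varphi^+=\one_U\,\one_\psi\,\Theta,\qquad \varphi^-=\one_U\,\one_{\neg\psi}\,\Theta .\qedhere$$
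\end{proof}

\section{Rationality of the Serre series}
Let $X$ be a scheme of finite type over $O$, and let $n=\dim X_K$. For $x_0\in X(\F_q)$, the local Serre series at $x_0$ counts the liftable jets that reduce to $x_0$. We can now prove the main result.

\begin{theorem}\label{main}
Suppose that $p>(n+1)!$. Then there are an integer $M$ and an elementary function $\varphi$ on $O^M$ such that
$$P(T)=\int_{O^M}\varphi(u)\,T^{v(u_1)}\,du .$$
Let $F$ be the product of $u_1$ and the nonzero polynomials describing $\varphi$. If $F$ has an embedded resolution, then
$$P(T)\in\Q\big[T,\ (1-q^aT^b)^{-1}\ :\ a\in\Z,\ b\ge1\big].$$
The same holds for the local series. If $X$ is defined over $\F_q[t]$, then $F$ can be taken over $\F_q[t]$, and an embedded resolution over $\F_q$ suffices.
\end{theorem}
\begin{proof}
First let $X$ be affine. By the first assertion of Lemma~\ref{integral}, Theorem~\ref{elim} applies to the systems $\cS_{x,\sigma}$, with $X_0$ defined by the equations of $X$. Substitute the resulting expression for $\one_{A_X}$ in the formula of Lemma~\ref{integral}. By Tonelli's theorem, this gives the required integral. For the local series we add the quantifier-free condition $x\equiv x_0\bmod t$.

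For general $X$, the series $P$ is the finite sum of the local series at the points of $X(\F_q)$. Each of them can be computed in an affine neighbourhood. Their integrands can be added after introducing dummy variables.

Rationality follows from Lemma~\ref{rational}. For the last assertion, take $k_0=\F_q(t)$, clear denominators, and use the remark at the end of Section~\ref{comp}.
\end{proof}

We end with two further applications of Theorem~\ref{elim}. In both, we assume that every nonzero polynomial over $K$ has an embedded resolution.

The Greenberg function $\beta(m)$ of $X$ is the least $k\ge m$ such that every $k$-jet truncates to a liftable $m$-jet. Greenberg's theorem gives a linear upper bound for it.

\begin{corollary}
Let $X\subset\A^d_O$ be closed, with $\dim X_K=n$ and $p>(n+1)!$. There is an integer $e\ge1$ such that, for large $m$, the function $\beta(m)$ is affine on each residue class modulo $e$.
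\end{corollary}
\begin{proof}
For $k\ge m$, we have $k<\beta(m)$ exactly when some $x\in O^d$ satisfies $v(f_j(x))>k$ for all $j$ and is not congruent modulo $t^{m+1}$ to a point of $X(O)$. Such $x$ form an open set, which is nonempty if and only if it has positive measure. By Theorem~\ref{elim}, this says that $\varphi^-(x,(tu)^{-1},h)$ is positive on a set of positive measure on which $v(u)=m$ and all $v(f_j(x))>k$.

Resolve the product of $u$, the nonzero $f_j$, and the polynomials describing this function. In the charts of Section~\ref{comp}, these conditions become Presburger conditions on $m$, $k$ and the $v(w_i)$. Each set on which the $v(w_i)$ are fixed has positive measure. Hence the graph of $\beta$ is a Presburger set, and the assertion follows.
\end{proof}

\begin{corollary}
Fix $n$, $l$ and $\delta$, with $p>(n+1)!$. Choose $l$ polynomials of degree at most $\delta$ in $n$ variables, with independent Haar-random coefficients in $O$. Let $\rho_m$ be the probability that they have a common zero modulo $t^m$. Then $\sum\rho_mT^m$ is rational, and the probability that they have a common zero in $O^n$ is a rational number.
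\end{corollary}
\begin{proof}
Apply Theorem~\ref{elim} to the system $\{\sigma f_1,\dots,\sigma f_l\}$, with $\sigma$ and the coefficients as parameters and with $X_0=\A^n$. Put $\sigma=u^{-1}$ and integrate against $|u|^{-1}T^{v(u)}$. Lemma~\ref{rational} shows that $\sum\rho_mT^m\in\Q(T)$. By compactness of $O^n$, the last probability is $\lim\rho_m$. This limit is the value at $T=1$ of the rational function $(1-T)\sum\rho_mT^m$.
\end{proof}

\end{document}
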